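\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{rmk*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\occ}{\operatorname{occ}}

\title[]{C$^*$-simple groups with commuting subnormal subgroups are C$^*$-selfless}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Robert asked whether every nontrivial C$^*$-simple group $\Gamma$ is \emph{C$^*$-selfless}, meaning that $C^*_r(\Gamma)$ with its canonical trace is selfless in the sense of \cite{Rob}; see \cite[Problem XCI]{STW}. Selflessness implies strict comparison and stable rank one \cite[Theorem 3.1]{Rob}. For finitely generated groups with rapid decay the matter is settled: Barnett, Gondek and Kalantar \cite{BGK} deduced C$^*$-simplicity from triviality of the amenable radical, and Amrutam, Chen and Wasilewski \cite{ACW} strengthened the conclusion to selflessness. Other known cases, such as \cite{AGKP,Oz,Vig,Ari}, use the geometry or dynamics of particular groups. The permanence theorems for direct products \cite[Theorem 2]{Oz} and finite extensions \cite{Bell} start from groups that are already known to be C$^*$-selfless.

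In this note we answer Robert's question, with no analytic or geometric hypothesis, for all groups in which some nontrivial subnormal subgroup has nontrivial centralizer. In particular, \emph{the direct product of any two nontrivial C$^*$-simple groups is C$^*$-selfless}. We do not settle the question for arbitrary groups.

Following Ozawa \cite{Oz}, who builds on \cite{HP}, we look for an approximate isometry $T$ with small range such that $T+T^*$ lies in the group algebra. As in \cite{ACW}, the coefficients are random. Without rapid decay, however, moments no longer control norms. Instead, we orient a Cayley graph so that few edges enter each vertex, a device familiar from the theory of Littlewood functions \cite{GGMT}, and estimate the interference between edges with a common endpoint. In a product of two groups, random signs destroy this interference unless one label keeps reappearing on the incoming edges. The main point (Lemma~\ref{thin}) is that this cannot go on along a long random walk. To keep the number of parameters polynomial, we simulate the walk by a unitary matrix over the group algebra.

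\medskip

All groups are countable. Group elements act on $\ell^2\Gamma$ by left translation, bounded functions act by multiplication, and $|Z|^2=Z^*Z$. Tuples may have repeated entries. A tuple $(g_i)_{i\le m}$ \emph{$\eps$-lands} in $U\subset\Gamma$ if, for every $v\in\Gamma$, we have $g_iv\notin U$ for at most $\eps m$ indices $i$. For $\Lambda\le\Gamma$, the set $U$ is \emph{$\Lambda$-attracting} if for every $\eps>0$ some tuple in $\Lambda$ $\eps$-lands in $U$. We omit $\Lambda$ when $\Lambda=\Gamma$. A \emph{$(U,\eps)$-creation operator} is an operator $T\in B(\ell^2\Gamma)$ with
\[
T+T^*\in\C\Gamma,\qquad \|T^*T-1\|\le\eps,\qquad \|1_{U^c}T\|\le\eps .
\]
We say that an infinite group $\Gamma$ has \emph{property} (C) if for every finite $F\subset\Gamma$ there is $U\subset\Gamma$ such that the sets $fU$, $f\in F$, are pairwise disjoint, and $(U,\eps)$-creation operators exist for all $\eps>0$. The first lemma is Ozawa's argument.

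\begin{lem}\label{oz}
Groups with property \textup{(C)} are $C^*$-selfless.
\end{lem}

\begin{proof}
Let $A=C^*_r(\Gamma)$, with canonical trace $\tau$. Letting $F$ exhaust $\Gamma$ and $\eps\to0$, we obtain $T$ in a norm ultrapower $B(\ell^2\Gamma)^{\mathcal U}$ such that $T+T^*\in A^{\mathcal U}$ and $T^*aT=\tau(a)1$ for $a\in A$. The universal C$^*$-algebra generated by $A$ and an isometry satisfying the last relation is the reduced free product of $(A,\tau)$ with the Toeplitz algebra in its vacuum state; see \cite[Section 5]{Oz} and \cite[Example 4.6.11]{BO}. By restriction we get a $*$-homomorphism $(A,\tau)*(C[-2,2],\text{semicircle})\to A^{\mathcal U}$ extending the diagonal embedding. Its domain is simple with a unique trace \cite{Avi}, so it is injective and trace preserving. Now apply \cite[Theorem 2.6]{Rob}.
\end{proof}

\begin{lem}\label{transfer}
Let $\Lambda\le\Gamma$ have property \textup{(C)}, and let $U\subset\Gamma$ be $\Lambda$-attracting. Then $(U,\eps)$-creation operators exist for all $\eps>0$.
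\end{lem}

\begin{proof}
Take a tuple in $\Lambda$ that $\eps$-lands in $U$. Let $s_1,\dots,s_q$ be its distinct entries and $\mu_1,\dots,\mu_q$ their relative frequencies. Choose $t_1,\dots,t_q\in\Lambda$ such that the elements $s_kt_j$ are distinct. Then choose $V\subset\Lambda$ such that the sets $s_kt_jV$ are disjoint, and a $(V,\delta)$-creation operator $T$. Copying $V$ and $T$ to each right coset of $\Lambda$, we regard $V$ as a subset of $\Gamma$ and $T$ as an operator on $\ell^2\Gamma$. Put
\[
a_j=\sum_{k=1}^q e^{2\pi ijk/q}\mu_k^{1/2}s_kt_j,\qquad S=q^{-1/2}\sum_{j=1}^qa_jTa_j^* .
\]
Then $S+S^*\in\C\Gamma$ and $q^{-1}\sum_ja_ja_j^*=1$. For $f\in\ell^\infty\Gamma$, the operator $1_Va_j^*fa_{j'}1_V$ vanishes if $j\ne j'$, and is multiplication by $1_V\sum_k\mu_kf(s_kt_j\,\cdot)$ if $j=j'$. Since $\|T-1_VT\|\le\delta$, it follows that $S^*S=1+O_q(\delta)$ and $\|1_{U^c}S\|^2\le\eps+O_q(\delta)$. Both $\eps$ and $\delta$ were arbitrary.
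\end{proof}

It remains to produce creation operators on a direct product. We first need almost Ramanujan tuples. The norm bound in the next lemma is an instance of the operator amplification of Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}, which builds on \cite{BT,TS}. We do not need an explicit construction, so we can give a short version of their argument.

\begin{lem}\label{ram}
Let $\Gamma$ be nonamenable, let $U,U'\subset\Gamma$ be attracting, and let $\kappa,\eps>0$. For all large $m$ in some geometric progression, there is a tuple $(g_i)_{i\le m}$ such that $\|\sum_ig_i\|\le m^{1/2+\kappa}$, the tuple $(g_i)$ $\eps$-lands in $U$, and $(g_i^{-1})$ $\eps$-lands in $U'$.
\end{lem}

\begin{proof}
By Kesten's theorem, there is a tuple, of length $n_0$ say, whose average has norm $\theta<1$. Fix $s\ge2$, let $j$ be large, and put $\lambda=\theta^j$ and $Q=\mathbb Z/n_0^j\mathbb Z$. The $j$-fold products form a tuple $(t_x)_{x\in Q}$ whose average $\bar t$ has norm at most $\lambda$. By Hoeffding's inequality, there is a tuple $\Delta$ in $Q^s$, of length $d=O_{s,n_0}(j\lambda^{-2})$, over which every nontrivial character has average of modulus at most $\lambda$. On $\ell^2(Q^s,\ell^2\Gamma)$ define
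\[
G\psi(z)=\frac1d\sum_{\delta\in\Delta}\psi(z-\delta),\qquad \Pi_i\psi(z)=t_{z(i)}\psi(z)\quad(1\le i\le s).
\]
Then $G=J+G'$, where $J$ is the projection onto the constant functions and $\|G'\|\le\lambda$.

In $\Pi_sG\cdots\Pi_1G$, expand each $G$, and group the terms according to the first position $a$ and the last position $b$ at which $J$ occurs. Such a group has $s-1-(b-a)$ factors $G'$ outside these positions. Its middle part is $J$ if $a=b$, and otherwise it is
\[
J\Pi_{b-1}G\cdots G\Pi_aJ=J\otimes\bar t^{\,b-a}.
\]
Indeed, for fixed increments from $\Delta$ and a uniform starting point, the coordinates read by $\Pi_a,\dots,\Pi_{b-1}$ are independent and uniform. Counting also the term without $J$, we get $\|\Pi_sG\cdots\Pi_1G\|\le(s+1)^2\lambda^{s-1}$.

The compression of $(\Pi_sG\cdots\Pi_1G)^k$ to the constant functions is the average of a tuple in $\Gamma$ of length $w=|Q|^sd^{sk}$. Its norm is at most $((s+1)^2\lambda^{s-1})^k$, and this is at most $w^{-1/2+\kappa/2}$ if we take $s$, then $j$, then $k$ large. Finally, consider the tuple of all products $uvu'^{-1}$. Here $u$ and $u'$ run over fixed tuples that $\eps$-land in $U$ and $U'$, and $v$ runs over the $l$-fold products of the tuple just constructed. It has the required properties for all large $l$.
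\end{proof}

Suppose that $\|\sum_ig_i\|\le K/3$, and put $M=\sum_i(g_i+g_i^{-1})$. For a strictly positive $\phi_0\in\ell^2\Gamma$, the function $\phi=\sum_{j\geq0}K^{-j}M^j\phi_0$ is strictly positive and satisfies $M\phi\le K\phi$. Call $v\to g_iv$ an \emph{edge} with label $i$ and \emph{slope} $\phi(v)/\phi(g_iv)$. For all $t>0$, the inequality $M\phi\le K\phi$ shows that
\begin{equation}\label{slope}
\begin{gathered}
\text{at most $Kt$ edges of slope $\le t$ leave any point, and}\\
\text{at most $K/t$ edges of slope $\ge t$ enter any point.}
\end{gathered}
\end{equation}
In particular, all slopes are at most $K$. The same holds for $(g_i^{-1})$, with the same $\phi$.

For $\psi\in\ell^2(\Gamma,\C^d)$, write $\rho_\psi(v)=\|\psi(v)\|^2$. Call $\psi$ \emph{flat} if, for each $v$, all coordinates of $\psi(v)$ have the same modulus. The unitaries in the next lemma are coined quantum walks \cite{AAKV}, whose coin satisfies an uncertainty relation of the kind studied in \cite{FHS}.

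\begin{lem}\label{walk}
Let $p$ be large, let $(h_a)_{a\le p}$ be a tuple with $\|\sum_ah_a\|\le p^{2/3}/3$, and let $\mu=p^{-1}\sum_a\delta_{h_a}$. There are unitaries $u_j\in M_{p^2}(\C\Gamma)$, $j\ge1$, such that
\[
\|\rho_{u_j\psi}-\mu^{*j}*\rho_\psi\|_1\le7jp^{-1/16}\|\psi\|^2
\]
for all flat $\psi$. The same holds for $u_j^*$ and the tuple $(h_a^{-1})$.
\end{lem}

\begin{proof}
Put $K=p^{2/3}$ and $\eta=p^{-1/8}$. Split $\C^{p^2}$ into $p$ blocks of $p$ coordinates, with projections $Q_a$. Call $z\in\C^{p^2}$ \emph{balanced} if
\[
\Big|\sum_{a\in I}\|Q_az\|^2-\frac{|I|}p\|z\|^2\Big|\le\eta\|z\|^2\qquad\text{for all }I\subset\{1,\dots,p\}.
\]
There is a unitary $W$ such that $Wz$ and $W^*z$ are balanced whenever $z$ is supported on at most $K$ blocks. Indeed, let $W$ be Haar distributed. For fixed $z$ and $I$, concentration of measure on the sphere shows that the inequality for $Wz$, or for $W^*z$, holds with $\eta/2$ in place of $\eta$ outside an event of probability $2e^{-c_0p^{7/4}}$, where $c_0>0$ is absolute. There are at most $4^p$ choices of $I$ and of the supporting blocks. For each of them it suffices to test a $1/4$-net of the unit sphere, with at most $9^{2p^{5/3}}$ points.

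Let $S=\sum_aQ_a\otimes h_a$ and $u_j=S(WS)^{j-1}$. Let $S_+$ be obtained from $S$ by keeping only the edges of slope at least $1$. Given a flat unit vector $\psi$, put $\psi_i=(WS_+)^i\psi$, so that $\|\psi_i\|\le1$. By \eqref{slope}, every value of a function in the range of $S_+$ is supported on at most $K$ blocks. Hence all values of all $\psi_i$ are balanced. Using \eqref{slope} again,
\[
\|(S-S_+)\psi_i\|^2\le K/p+\eta\le2\eta,\qquad \|\rho_{S\psi_i}-\mu*\rho_{\psi_i}\|_1\le2\eta .
\]
As $\rho_{S\psi_i}=\rho_{\psi_{i+1}}+\rho_{(S-S_+)\psi_i}$, we get $\|\rho_{\psi_j}-\mu^{*j}*\rho_\psi\|_1\le4j\eta$. Also $\|Wu_j\psi-\psi_j\|\le j\sqrt{2\eta}$, so $\|\rho_{u_j\psi}-\rho_{\psi_j}\|_1\le3j\sqrt\eta$. This proves the estimate. The same argument applies to $u_j^*=S^*(W^*S^*)^{j-1}$.
\end{proof}

From now on, $c=10^{-5}$, and $\sigma$ denotes the random vector $\alpha\otimes\beta\in\R^n\otimes\R^n$, where $\alpha$ and $\beta$ are independent and uniform in $\{\pm1\}^n$. Its coordinates are orthonormal random variables.

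\begin{lem}\label{thin}
Let $\Gamma$ be nonamenable, let $V\subset\Gamma$ be attracting, and let $\eps>0$. For arbitrarily large $n$ there are real linear maps $y:\R^n\otimes\R^n\to\C\Gamma$ and $Y:\R^n\otimes\R^n\to B(\ell^2\Gamma)$ such that
\begin{enumerate}
\item[(a)] $\E|Y(\sigma)|^2\le\E|y(\sigma)|^2=1$ and $\E|1_{V^c}y(\sigma)|^2\le2\sqrt\eps$;
\item[(b)] $\E|y(\sigma)-Y(\sigma)|^2\le n^{-c}$;
\item[(c)] $\E|Y(\sigma_0)^*1_BY(\sigma)|^2\le n^{-c}$ for every $B\subset\Gamma$ and every possible value $\sigma_0$ of $\sigma$.
\end{enumerate}
The map $y(\cdot)^*$ has the same properties, with another map in place of $Y$.
\end{lem}

\begin{proof}
Let $(h_a)_{a\le p}$ be given by Lemma~\ref{ram}, with $U=U'=V$, $\kappa=c$ and $p$ large. Put
\[
n=p^7,\qquad L=\lfloor p^{1/32}\rfloor,\qquad r=\lfloor L^{1/16}\rfloor,\qquad D=Lp^2,
\]
so that $r\sim n^{1/3584}$. Let $(k_a)_{a\le n}$ be the tuple of $7$-fold products of the $h_a$, and let $\nu=\mu^{*7}$ be its distribution. This tuple and its inverse $\eps$-land in $V$, and $\|\sum_ak_a\|\le n^{1/2+c}$. By Lemma~\ref{walk}, the unitary $P=\bigoplus_{l=1}^Lu_{7l}\in M_D(\C\Gamma)$ satisfies
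\begin{equation}\label{sim}
\Big\|\rho_{P\psi}-\frac1L\sum_{l=1}^L\nu^{*l}*\rho_\psi\Big\|_1\le\frac{49}L\|\psi\|^2\qquad\text{for flat }\psi .
\end{equation}
For $1\le j\le D$, let $s_j=j+2Dj^2$. The sum $s_i+s_j$ is less than $n$ and determines $\{i,j\}$. So the vectors $\vartheta_a=(e^{2\pi ias_j/n})_{j\le D}$ satisfy, for $z\in\C^D$,
\begin{equation}\label{frame}
\frac1n\sum_a|\vartheta_a^*z|^2=\|z\|^2,\qquad\frac1n\sum_a|\vartheta_a^*z|^4\le2\|z\|^4 .
\end{equation}

Consider the random walk $X_0=v$, $X_t=k_{a_t}X_{t-1}$, where the labels $a_t$ are independent and uniform. For a family $\mathcal B=(B_a)_{a\le n}$ of subsets of $\Gamma$, define
\[
\occ(\mathcal B)=\sup_v\frac1L\sum_{t=3}^{L+2}\PP_v(X_t\in B_{a_t}).
\]
Let $\xi\in\ell^2\Gamma$ be a unit vector. We claim that for any finitely many flat $\psi_j$ with $\sum_j\rho_{\psi_j}\le\nu*|\xi|^2$,
\begin{equation}\label{key}
\frac1n\sum_{a,j}\|1_{B_a}k_a\vartheta_a^*P\psi_j\|^2\le\big(2\occ(\mathcal B)+98/L\big)^{1/2}.
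\end{equation}
To see this, let $f(v)$ be the proportion of labels $a$ with $k_av\in B_a$, and let $\rho=\sum_j\rho_{P\psi_j}$, which has mass at most $1$. By \eqref{frame} and the Cauchy--Schwarz inequality, the left side is at most $\langle\sqrt{2f},\rho\rangle\le\langle2f,\rho\rangle^{1/2}$. By \eqref{sim}, $\langle f,\rho\rangle\le\occ(\mathcal B)+49/L$.

Next, apply \eqref{slope} to $(k_a)$ with $K=3n^{1/2+c}$. Let $E_a$ be the set of endpoints of the edges with label $a$ and slope at least $K/r$. Each point lies in at most $r$ of the sets $E_a$. For each $v$, the proportion of labels with $k_av\notin E_a$ is at most $9n^{2c}/r\le r^{-1/2}$. Let
\[
E_a'=\Big\{v\in E_a:\ \sum_{t=0}^L\PP_v(X_t\in E_a)\le\sqrt L\Big\}
\]
be the part of $E_a$ from which the walk rarely returns to $E_a$. The Markov property at the first visit to $E_b'$ during $[3,L+2]$ gives, for each fixed label $b$,
\begin{equation}\label{rare}
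\occ\big((E_b')_{a\le n}\big)\le L^{-1/2}.
\end{equation}
Nevertheless, a step with label $a$ usually ends in $E_a'$. Indeed, for a fixed time $t'$, the number of $t\in[3,L+2]$ with $X_{t'}\in E_{a_t}$ is at most $r$ plus the number of pairs of equal labels among $a_3,\dots,a_{L+2}$. Its mean is at most $r+L^2/n\le2r$. By the Markov property at time $t$,
\[
\sqrt L\sum_{t=3}^{L+2}\PP_v(X_t\in E_{a_t}\setminus E_{a_t}')\le\sum_{t=3}^{L+2}\sum_{t'=t}^{t+L}\PP_v(X_{t'}\in E_{a_t})\le4rL .
\]
Therefore
\begin{equation}\label{usual}
\occ\big((\Gamma\setminus E_a')_{a\le n}\big)\le r^{-1/2}+4rL^{-1/2}=O(r^{-1/2}).
\end{equation}

Now define
\begin{align*}
y(\alpha\otimes\beta)&=\frac1{n\sqrt D}\sum_{a,b}\alpha_a\beta_b\,k_a(\vartheta_a^*P\vartheta_b)k_b,\\
Y(\alpha\otimes\beta)&=\frac1{n\sqrt D}\sum_{a,b}\alpha_a\beta_b\,1_{E_a'}k_a(\vartheta_a^*P\vartheta_b)1_{E_b}k_b .
\end{align*}
The functions $\psi_b=(nD)^{-1/2}\vartheta_b\otimes k_b\xi$ are flat, and $\sum_b\rho_{\psi_b}=\nu*|\xi|^2$. For $B\subset\Gamma$ we have
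\[
\E\|1_By(\sigma)\xi\|^2=\frac1n\sum_{a,b}\|1_Bk_a\vartheta_a^*P\psi_b\|^2,
\]
and similarly for $Y$. So (a) follows from \eqref{frame}, and from \eqref{key} with $B_a=V^c$. For (b), insert the two indicator functions in turn. By \eqref{key} and \eqref{usual}, inserting $1_{E_a'}$ causes a mean square error $O(r^{-1/4})$. By \eqref{frame}, inserting $1_{E_b}$ causes one of at most $\sum_b\|1_{E_b^c}\psi_b\|^2\le r^{-1/2}$. This proves (b), since $r^{-1/4}=o(n^{-c})$.

For (c), fix $\sigma_0=\alpha\otimes\beta$. At each point, at most $r$ terms of $\sum_b\beta_b1_{E_b}\psi_b$ are nonzero. We can therefore write this function as a sum of $r$ flat functions $\psi_j'$ with $\sum_j\rho_{\psi_j'}\le\nu*|\xi|^2$. Then
\[
Y(\sigma_0)\xi=n^{-1/2}\sum_{a,j}\alpha_a1_{E_a'}k_a\vartheta_a^*P\psi_j',
\]
and at each point at most $r^2$ terms of this sum are nonzero. By the Cauchy--Schwarz inequality, \eqref{key} and \eqref{rare}, for every $b$,
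\[
\|1_{E_b'}Y(\sigma_0)\|^2\le r^2(2L^{-1/2}+98/L)^{1/2}\le n^{-c}.
\]
Write $Y(\sigma)=\sum_{a,b}\sigma_{ab}Y_{ab}$. Since $Y_{ab}=1_{E_a'}Y_{ab}$,
\[
\E\|Y(\sigma_0)^*1_BY(\sigma)\xi\|^2=\sum_{a,b}\|Y(\sigma_0)^*1_{E_a'}1_BY_{ab}\xi\|^2\le n^{-c}\sum_{a,b}\|Y_{ab}\xi\|^2\le n^{-c}.
\]
Finally, $y(\cdot)^*$ is given by the same formula as $y$, with $(k_a^{-1})$ and $P^*$ in place of $(k_a)$ and $P$, and with $\alpha$ and $\beta$ interchanged.
\end{proof}

We will replace $\sigma$ by a sample of polynomial size. Below, $\sigma'$ is an independent copy of $\sigma$.

\begin{lem}\label{sample}
Let $n$ be large, $N=n^2$, $N^{20}\le m\le N^{21}$ and $\Theta=(\log m)^5$. There are values $\sigma_1,\dots,\sigma_m$ of $\sigma$ such that the following hold for all real linear maps $Z$ and real bilinear maps $Z'$ from $\R^n\otimes\R^n$ to the bounded operators on a Hilbert space.
\begin{enumerate}
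\item[(i)] $(1-1/N)\,\E|Z(\sigma)|^2\le m^{-1}\sum_i|Z(\sigma_i)|^2\le(1+1/N)\,\E|Z(\sigma)|^2$.
\item[(ii)] For every set $I$ of indices,
\[
\sum_{i\in I}|Z(\sigma_i)|^2\le\min\big\{10\sqrt{m|I|},\ \Theta|I|+N^5\big\}\,\E|Z(\sigma)|^2 .
\]
\item[(iii)] If $\mathcal D$ is a set of ordered pairs of distinct indices in which every index occurs at most $\Delta$ times, then
\[
\sum_{(i,k)\in\mathcal D}|Z'(\sigma_i,\sigma_k)|^2\le(\Theta|\mathcal D|+N^5\Delta)\,\E|Z'(\sigma,\sigma')|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The covariance matrices of $\sigma$ and $\sigma\otimes\sigma'$ are identity matrices. Each assertion thus follows from a bound on the eigenvalues of $\sum\sigma_i\sigma_i^{\mathsf T}$ or of $\sum(\sigma_i\otimes\sigma_k)(\sigma_i\otimes\sigma_k)^{\mathsf T}$. So we may assume that $Z$ and $Z'$ are inner products with real unit vectors $\omega$. We take independent copies $\sigma_i$ of $\sigma$, and show that the assertions hold with probability tending to $1$.

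By Hoeffding's inequality, we may assume that the empirical mean of each product of two or four coordinates is within $N^{-2}$ of its expectation. This gives (i). Recall Bonami's inequality: $\|f\|_q\le(q-1)^{d/2}\|f\|_2$ for $q\ge2$ and polynomials $f$ of degree $d$ in independent signs \cite[Theorem 9.21]{OD}. It gives $\E\langle\sigma,\omega\rangle^4\le81$, and hence $m^{-1}\sum_i\langle\sigma_i,\omega\rangle^4\le82$. The first bound in (ii) follows by the Cauchy--Schwarz inequality.

For (iii), fix a unit vector $\omega\in\R^{N^2}$, and call $(i,k)$ \emph{bad} if $\langle\sigma_i\otimes\sigma_k,\omega\rangle^2>\Theta/2$. By Bonami's inequality with $q=3\log m$, a pair of distinct indices is bad with probability at most $m^{-3}$. Disjoint pairs are independent, so the probability that there are $N^2$ disjoint bad pairs is at most $m^{-N^2}$. We may thus assume that this happens for no $\omega$ in a $1/4$-net of the unit sphere with at most $9^{N^2}$ points. For $\omega$ in the net, all bad pairs then meet a set of at most $2N^2$ indices. So $\mathcal D$ contains at most $2N^2\Delta$ bad pairs, each contributing at most $N^2$, and the sum in (iii) is at most $\Theta|\mathcal D|/2+2N^4\Delta$. Passing from the net to the sphere costs a factor $2$. The second bound in (ii) is proved in the same way, with indices in place of pairs.
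\end{proof}

\begin{lem}\label{product}
Let $\Gamma_1$ and $\Gamma_2$ be nonamenable. Let $U,U'\subset\Gamma_1$ be disjoint attracting sets, and let $V\subset\Gamma_2$ be attracting. Then $\Gamma_1\times\Gamma_2$ has $((U\cup U')\times V,\eps)$-creation operators for all $\eps>0$.
\end{lem}

\begin{proof}
Fix $\eps\in(0,1)$, and apply Lemma~\ref{thin} to $\Gamma_2$ and $V$, with $n$ large. Apply Lemma~\ref{ram} to $\Gamma_1$, $U$ and $U'$, with $\kappa=c/400$ and $N^{20}\le m\le N^{21}$, where $N=n^2$. Then \eqref{slope} holds for $(g_i)$ with $K=3m^{1/2+\kappa}$, and
\begin{equation}\label{sizes}
N^{10}\le K,\qquad K^2/m\le9n^{c/4}.
\end{equation}
Take $\sigma_i$ from Lemma~\ref{sample}, and write $y_i=y(\sigma_i)$ and $Y_i=Y(\sigma_i)$. Let $g_i^+$ be the partial isometry obtained from $g_i$ by keeping only the edges of slope at least $1$. Put
\[
x=m^{-1/2}\sum_ig_i\otimes y_i,\qquad R=m^{-1/2}\sum_ig_i^+\otimes y_i,\qquad R'=(x-R)^* .
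\]
We will show that, as $n\to\infty$,
\begin{equation}\label{goal}
\|R^*R-1\|=o(1),\qquad\|(1-1_{U\times V})R\|^2\le12\sqrt\eps+o(1).
\end{equation}
The operator $R'$ is built like $R$ from $(g_i^{-1})$, $(y_i^*)$ and the edges of slope greater than $1$. The same proof therefore gives \eqref{goal} for $R'$ and $U'$. As $U\cap U'=\emptyset$, we get $\|R^*R'\|=O(\eps^{1/4})$ for large $n$. Since $x+x^*=(R+R')+(R+R')^*$, the operator $(R+R')/\sqrt2$ is then a $((U\cup U')\times V,O(\eps^{1/4}))$-creation operator, as required.

To prove \eqref{goal}, we use the following form of the Cauchy--Schwarz inequality. Suppose that an operator $Z$ on $\ell^2(\Gamma_1,\ell^2\Gamma_2)$ is given by $Z\zeta(u)=\sum_{e:v\to u}Z_e\zeta(v)$, for a family of arrows $e$ with operator weights $Z_e$. If at most $b$ arrows enter any point, then
\begin{equation}\label{cs}
\|Z\|^2\le b\,\sup_v\Big\|\sum_{e\text{ leaving }v}|Z_e|^2\Big\| .
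\end{equation}
Write $g_i^+=\sum_tg_i^{(t)}$, where $t$ runs over the $O(\log m)$ powers of $2$ in $[1,K]$, and $g_i^{(t)}$ keeps the edges of slope in $[t,2t)$.

\emph{Replacing $y_i$ by $Y_i$.} By \eqref{slope}, \eqref{cs}, Lemma~\ref{sample}(ii) and Lemma~\ref{thin}(b),
\[
\Big\|\sum_ig_i^{(t)}\otimes(y_i-Y_i)\Big\|^2\le\frac Kt(2\Theta Kt+N^5)n^{-c}\le3\Theta K^2n^{-c}.
\]
By \eqref{sizes}, the operator $R_0=m^{-1/2}\sum_ig_i^+\otimes Y_i$ therefore satisfies $\|R-R_0\|=o(1)$. For $A\subset\Gamma_1$ and $B\subset\Gamma_2$,
\begin{equation}\label{expand}
R_0^*1_{A\times B}R_0=\frac1m\sum_{i,k}(g_k^+)^*1_Ag_i^+\otimes Y_k^*1_BY_i .
\end{equation}

\emph{The terms with $i\ne k$.} Fix $t$ and $t'$, and let
\[
Z=\sum_{i\ne k}(g_k^{(t')})^*1_Ag_i^{(t)}\otimes Y_k^*1_BY_i .
\]
This operator has an arrow $v\to u$ of weight $Y_k^*1_BY_i$ whenever $g_iv=g_ku\in A$, $i\ne k$, and the two edges have slopes in $[t,2t)$ and $[t',2t')$ respectively. By \eqref{slope}, at most $2K^2t'/t$ arrows enter any point. Fix $v$. The arrows leaving $v$ correspond to a set of at most $M=2K^2t/t'$ pairs $(i,k)$, in which each index occurs at most $K/t'$ times as a first entry.

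Call $k$ \emph{popular} if it is the second entry of more than $N^5$ of these pairs. For each popular $k$, apply Lemma~\ref{sample}(ii) to the linear map $Y_k^*1_BY(\cdot)$, and then Lemma~\ref{thin}(c). This shows that the pairs with popular second entry contribute at most $(\Theta+1)Mn^{-c}$ to $\sum|Y_k^*1_BY_i|^2$. To the remaining pairs, apply Lemma~\ref{sample}(iii) with $\Delta=K/t'+N^5$. We have $N^5\Delta\le M$, by \eqref{sizes} and $t'\le K$. So, by Lemma~\ref{thin}(c) again, these pairs also contribute at most $(\Theta+1)Mn^{-c}$. Now \eqref{cs} gives
\[
\|Z\|^2\le8(\Theta+1)K^4n^{-c}.
\]
Summing over $t$ and $t'$ and using \eqref{sizes}, we see that the terms with $i\ne k$ contribute $O(\Theta^{1/2}(\log m)^2n^{-c/4})=o(1)$ to \eqref{expand}.

\emph{The terms with $i=k$.} They form a diagonal operator, whose value at $v\in\Gamma_1$ is $m^{-1}\sum_{i\in I}|1_BY_i|^2$. Here $I$ is the set of labels of the edges of slope at least $1$ from $v$ into $A$. We use Lemma~\ref{sample}(i), the first bound in Lemma~\ref{sample}(ii), and Lemma~\ref{thin}(a,b).
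\begin{itemize}
\item If $A=\Gamma_1$ and $B=\Gamma_2$, then $I$ omits at most $K=o(m)$ labels, so the value is $1+o(1)$.
\item If $A=U^c$ and $B=\Gamma_2$, then $|I|\le\eps m$, so the value is at most $10\sqrt\eps$.
\item If $A=\Gamma_1$ and $B=V^c$, then the value is at most $2\sqrt\eps+o(1)$.
\end{itemize}
These estimates are uniform in $v$, and \eqref{goal} follows.
\end{proof}

\begin{thm*}
Let $\Gamma$ be a $C^*$-simple group with a subnormal subgroup $H\ne\{e\}$ such that $C_\Gamma(H)\ne\{e\}$. Then $C^*_r(\Gamma)$ is selfless, and so has strict comparison and stable rank one. In particular, this holds for the direct product of any two nontrivial $C^*$-simple groups.
\end{thm*}

\begin{proof}
We use three known facts. First, a C$^*$-simple group acts topologically freely on its Furstenberg boundary \cite{KK}. Second, for $\Lambda\lhd G$, the group $G$ is C$^*$-simple if and only if both $\Lambda$ and $C_G(\Lambda)$ are \cite[Theorem 1.4]{BKKO}. Third, if $\Lambda\lhd G$ is C$^*$-simple and $C_G(\Lambda)=\{e\}$, then the action of $\Lambda$ on $\partial_F\Lambda$ extends to a topologically free action of $G$ \cite[Lemmas 5.2 and 5.3]{BKKO}. Recall also that nontrivial C$^*$-simple groups are nonamenable and have trivial center.

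Let $\Lambda\lhd G$ be as in the third fact, possibly with $G=\Lambda$, and let $F\subset G$ be finite. We claim that there is a $\Lambda$-attracting set $U\subset G$ whose translates $fU$, $f\in F$, are disjoint. Choose a nonempty open set $O\subset\partial_F\Lambda$ whose translates by $F$ are disjoint. Fix $z\in O$, and put $U=\{v\in G:vz\in O\}$. Take a continuous function $h\ge0$ with $h(z)=0$ and $h=1$ outside $O$. By minimality and strong proximality, $\inf_{s\in\Lambda}\int h\circ s\,d\nu=0$ for every Radon probability measure $\nu$. By the Hahn--Banach theorem, there are then averages of the functions $h\circ s$, $s\in\Lambda$, with arbitrarily small supremum. Thus $U$ is $\Lambda$-attracting, which proves the claim.

We draw two consequences.
\begin{enumerate}
\item[(I)] A product $\Gamma_1\times\Gamma_2$ of nontrivial C$^*$-simple groups has property (C). Indeed, let $F_i\subset\Gamma_i$ be finite, and pick $t\in\Gamma_1\setminus F_1^{-1}F_1$. Take attracting sets $U\subset\Gamma_1$ and $V\subset\Gamma_2$ with disjoint translates under $F_1\cup F_1t$ and $F_2$ respectively, and apply Lemma~\ref{product} with $U'=tU$.
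\item[(II)] If $\Lambda\lhd G$ is C$^*$-simple, has property (C) and has trivial centralizer, then $G$ has property (C). This follows from the claim and Lemma~\ref{transfer}.
\end{enumerate}

Now let $H=H_0\lhd H_1\lhd\dots\lhd H_k=\Gamma$. All the $H_i$ are C$^*$-simple. If $C_{H_{i+1}}(H_i)$ were trivial for every $i$, then $C=C_\Gamma(H)$ would be trivial, by induction on $k$. This is clear for $k\le1$. For $k\ge2$, the group $H_1$ normalizes $C$, so $[C,H_1]\subset C\cap H_{k-1}=\{e\}$, and therefore $C\subset C_\Gamma(H_1)=\{e\}$.

So there is a largest $i$ for which $C_i=C_{H_{i+1}}(H_i)$ is nontrivial. The subgroup $H_iC_i\cong H_i\times C_i$ has property (C), by (I). It is normal in $H_{i+1}$, and its centralizer there is the center of $C_i$, which is trivial. By (II), the groups $H_{i+1},\dots,H_k=\Gamma$ have property (C) in turn. Lemma~\ref{oz} and \cite[Theorem 3.1]{Rob} finish the proof.
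\end{proof}

\begin{rmk*}
The theorem applies to every group between a product of two nontrivial $C^*$-simple groups and the automorphism group of that product. It also applies to every wreath product $\Lambda\wr Q$ of nontrivial groups with $\Lambda$ $C^*$-simple. In a counterexample $\Gamma$ to Robert's question, any two nontrivial normal subgroups would intersect nontrivially, and $C^*_r(\Gamma)\otimes_{\min}C^*_r(\Gamma)$ would still be selfless.
\end{rmk*}

\begin{thebibliography}{99}

\bibitem{AAKV} D. Aharonov, A. Ambainis, J. Kempe and U. Vazirani, \emph{Quantum walks on graphs}, Proc. 33rd ACM STOC (2001), 50--59.

\bibitem{ACW} T. Amrutam, E. Chen and M. Wasilewski, \emph{Spectral gap, rapid decay, and selflessness}, arXiv:2612.23190.

\bibitem{AGKP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, \emph{Strict comparison in reduced group C$^*$-algebras}, Invent. Math. \textbf{242} (2025), 639--657.

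\bibitem{Ari} R. Arimoto, \emph{C$^*$-selflessness of groups of homeomorphisms}, arXiv:2609.29399.

\bibitem{Avi} D. Avitzour, \emph{Free products of C$^*$-algebras}, Trans. Amer. Math. Soc. \textbf{271} (1982), 423--435.

\bibitem{BGK} C. Barnett, J. Gondek and M. Kalantar, \emph{Groups with rapid decay and trivial amenable radical are C$^*$-simple}, arXiv:2610.08891.

\bibitem{Bell} J. Bell, \emph{Virtual C$^*$-selflessness}, arXiv:2612.03516.

\bibitem{BT} A. Ben-Aroya and A. Ta-Shma, \emph{A combinatorial construction of almost-Ramanujan graphs using the zig-zag product}, SIAM J. Comput. \textbf{40} (2011), 267--290.

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

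\bibitem{FHS} O. Fawzi, P. Hayden and P. Sen, \emph{From low-distortion norm embeddings to explicit uncertainty relations and efficient information locking}, J. ACM \textbf{60} (2013), Art. 44.

\bibitem{GGMT} M. Gerasimova, D. Gruber, N. Monod and A. Thom, \emph{Asymptotics of Cheeger constants and unitarisability of groups}, J. Funct. Anal. \textbf{278} (2020), 108457.

\bibitem{HP} U. Haagerup and G. Pisier, \emph{Bounded linear operators between C$^*$-algebras}, Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem{JMRW} F. G. Jeronimo, T. Mittal, S. Roy and A. Wigderson, \emph{Almost Ramanujan expanders from arbitrary expanders via operator amplification}, arXiv:2209.07024.

\bibitem{KK} M. Kalantar and M. Kennedy, \emph{Boundaries of reduced C$^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge Univ. Press, 2014.

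\bibitem{Oz} N. Ozawa, \emph{Proximality and selflessness for group C$^*$-algebras}, arXiv:2508.07938.

\bibitem{Rob} L. Robert, \emph{Selfless C$^*$-algebras}, Adv. Math. \textbf{478} (2025), 110409.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear C$^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{TS} A. Ta-Shma, \emph{Explicit, almost optimal, epsilon-balanced codes}, Proc. 49th ACM STOC (2017), 238--251.

\bibitem{Vig} I. Vigdorovich, \emph{Selfless reduced C$^*$-algebras of linear groups}, Proc. Lond. Math. Soc. \textbf{133} (2026), e70180.

\end{thebibliography}

\end{document}
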